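# Landau–Lifshitz equations from Hamiltonian dynamics at positive temperature for long-range ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nonlinear hydrodynamic limit is proven for the Hamiltonian dynamics of Heisenberg ferromagnets with couplings decaying like $|x|^{-d-\sigma}$, at fixed spin and fixed positive temperature. The limit is the fractional Landau–Lifshitz equation for $\sigma<\min(d,2)$ and classical or quantum spins, and the Landau–Lifshitz equation for $\sigma=2<d$ and classical spins. No noise is added and no ergodic hypothesis is made. The main tool is a diamagnetic inequality, which controls spin currents by the conserved free energy.

**MSC 2020:** 82C22, 82C10, 35Q60, 82B20

**Contents.** 1 Introduction · 2 Free energy estimates · 3 Identification of the limit points · 4 Hydrodynamic limit · A Long-range order

## 1 Introduction

We consider the large-scale motion of the magnetisation in Heisenberg ferromagnets
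$$
H=-\frac12\sum_{x,y}J_{xy}\,S_x\cdot S_y,\qquad \dot S_x=\sum_y J_{xy}\,S_x\times S_y, \tag{1.1}
$$
where $x,y$ run over a periodic lattice of $N=L^d$ sites and the $S_x$ are classical or quantum spins of size $s$. The coupling at lattice distance $r$ is positive and decays like $r^{-d-\sigma}$. It is summable, and neither the interaction, nor $s$, nor the inverse temperature $\beta\in(0,\infty)$ is scaled with $L$.

Below the Curie temperature, a slowly modulated magnetisation $u$ is expected to follow
$$
\partial_tu=-u\times(-\Delta)^{\sigma/2}u\qquad\text{on }\mathbb R\times\mathbb T^d. \tag{1.2}
$$
This is the Landau–Lifshitz equation for $\sigma=2$ and the half-wave maps equation for $\sigma=1$.

Deriving such equations from (1.1) in the presence of thermal fluctuations is an old problem; see [HH69] for the physical theory. The rigorous derivations known to us suppress the fluctuations, by starting from slowly varying spin configurations or by passing to a large-spin or mean-field limit. At fixed temperature, neighbouring spins differ by order one. The usual response is to replace microscopic currents by local equilibrium averages, but this needs ergodic properties which are out of reach for deterministic dynamics.

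We solve the problem in the following two cases, made precise in Assumptions 1.2 and 1.3.

a. Long-range couplings: $0<\sigma<\min(d,2)$, classical or quantum spins.

b. Marginal couplings: $\sigma=2<d$, classical spins.

In both cases the only dynamical inputs are the equation of motion and the conservation of energy and entropy.

The natural time scale is $\tau\asymp L^\sigma$ in case a and $\tau\asymp L^2/\log L$ in case b. We write $\rho_L(t)$ for the state at microscopic time $\tau t$, $\rho[X]$ for the expectation of $X$ in the state $\rho$, and $M(\varphi)=N^{-1}\sum_x\varphi(x)\cdot S_x$. The rescaled excess free energy $\mathcal F$ and the macroscopic energy $\mathcal E$ are defined in (1.5) and (1.8). The first result is global in time.

**Theorem** (see Theorem 3.5 below). *Let $\sup_L\mathcal F(\rho_L)<\infty$. Along a subsequence, the magnetisation in the state $\rho_L(t)$ has a limit law $\pi_t$ for every $t$. The family $(\pi_t)$ is a statistical weak solution of (1.2) with finite mean energy.*

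The second result identifies the limit for as long as (1.2) has a smooth solution.

**Theorem** (see Theorem 4.2 below). *Let $w$ be a smooth solution of (1.2) on $[0,T]$. Assume that $\sup_L\mathcal F(\rho_L)<\infty$ and that the initial magnetisation converges to $w(0)$. If $\sigma>1$, assume also that $\limsup_L\mathcal F(\rho_L)\le\mathcal E(w(0))$. Then the magnetisation converges to $w(t)$ for all $t\le T$.*

These hypotheses hold for Gibbs states whose spins have been rotated by a slowly varying rotation. Let $e=(0,0,1)$, let $\nu_h$ be the Gibbs state in the vanishing field (1.6) along $e$, and let $m_L=\nu_h[e\cdot S_x]\in[0,s]$ be its magnetisation.

**Theorem 1.1** (Hydrodynamic limit). *Let Assumptions 1.2 and 1.3 hold and let $\beta\in(0,\infty)$. Let $R:\mathbb T^d\to SO(3)$ be smooth and let $n$ be a smooth solution of (1.2) on $[0,T]$ with $n(0)=Re$. Let $\rho_L$ be obtained from $\nu_h$ by rotating each $S_x$ by $R(x)$.*

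i. *For every smooth $\varphi:\mathbb T^d\to\mathbb R^3$,*
$$
\lim_{L\to\infty}\ \sup_{0\le t\le T/s}\ \rho_L(t)\Big[\Big(M(\varphi)-m_L\int\varphi(x)\cdot n(m_Lt,x)\,dx\Big)^2\Big]=0 .
$$

ii. *There is $\beta_0<\infty$ such that $\liminf_L m_L>0$ for all $\beta\ge\beta_0$.*

The temperature and the short-range part of the interaction thus enter only through $m_L$. The amplitude of the modulation need not be small. A lift $R$ exists, for example, whenever $n(0)$ is homotopic to a constant.

The power-law tail may be arbitrarily weak, but it is essential. We do not treat $\sigma>2$, the nearest-neighbour model, or quantum spins at $\sigma=2$. We neither prove nor need that $m_L$ converges.

### 1.1 Motivation and applications

#### 1.1.1 Spin waves of finite amplitude

For $p\in\mathbb Z^d$ and any angle $\theta$, the helix
$$
n=(\sin\theta\cos\psi,\ \sin\theta\sin\psi,\ \cos\theta),\qquad \psi=2\pi p\cdot x-|2\pi p|^\sigma t\cos\theta,
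$$
solves (1.2) for all times. By Theorem 1.1, such a helix imprinted on a thermal state does not decay on the time scale $\tau$, and it precesses with frequency $m_L|2\pi p|^\sigma\cos\theta$. Fractional dispersion laws in long-range magnets are studied numerically in [SZZM23].

#### 1.1.2 Half-wave maps

The half-wave maps equation was introduced as a continuum limit of spin chains with inverse-square exchange [ZS15, LS18]. These chains have no magnetic order at positive temperature. Theorem 1.1 gives the equation a thermal origin in $d\ge2$. For $d=2$ the corresponding decay is $r^{-3}$, the one realised by planar dipolar systems [PMWB12].

### 1.2 Literature

**Literature on the derivation of (1.2).** Continuum limits for classical configurations of bounded rescaled energy were obtained in [SSB86] for nearest-neighbour couplings, and by Lenzmann and Sok [LS20] for $d=\sigma=1$. The latter is the closest earlier work. Both are zero-temperature results, in that the energy per site tends to its minimum. Quantum spins were treated in Kac-type, mean-field and large-spin limits in [MPS99, FKL07], and for low-energy wave packets in [KNPP26]. For stochastic dynamics with vanishing temperature see [GKMMN21].

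Euler equations at positive temperature have been derived from Hamiltonian dynamics after adding noise [OVY93], or under an ergodic hypothesis [NY03]. For the Cauchy problem for (1.2) see [SSB86, PG13, GL26].

**Literature on equilibrium states.** Long-range order for classical spins with power-law couplings goes back to [KP76, FILS78]. For quantum spins with nearest-neighbour couplings in $d\ge3$, spontaneous magnetisation is the subject of the preprint [O26]. Theorem 1.1 ii serves only to show that part i has content, and we prove it directly in Appendix A.

**Literature on the methods.** Lemma 2.1 is a diamagnetic inequality of the type found in [BFS79], proved for quantum spins through the cycle representation of [T93]. Bounding a current by the cost of a twist is the idea behind Bloch's theorem [B49]. We use the coherent states and trace inequality of [L73]. Measuring a few spins in order to learn about the others is in the spirit of [BH16]. Proposition 4.1 adapts the mollification argument of [CET94], Theorem 4.2 is a weak–strong argument as in [DS14], and Appendix A uses an induction over scales as in [D69].

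### 1.3 Notation

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\Lambda=(L^{-1}\mathbb Z/\mathbb Z)^d\subset\mathbb T^d$. Differences $x-y$ are represented in $(-\frac12,\frac12]^d$, and $f_x=f(x)$. We write $\langle\cdot,\cdot\rangle$ for the pairing on $\mathbb T^d$ and $\|\cdot\|$ for the $L^2$ norm. For $b\in\mathbb R^3$, $[b]$ is the matrix of $v\mapsto b\times v$. Constants $C,c>0$ do not depend on $L$.

### 1.4 Assumptions and general framework

**Assumption 1.2.** We have $0<\sigma\le2$ and $\sigma<d$. The function $J:\mathbb Z^d\setminus\{0\}\to(0,\infty)$ is even and $|z|^{d+\sigma}J(z)\to\kappa\in(0,\infty)$ as $|z|\to\infty$. For $x\ne y$ in $\Lambda$ we set $J_{xy}=\sum_{j\in\mathbb Z^d}J(L(x-y+j))$, and $J_{xx}=0$.

**Assumption 1.3.** One of the following holds.

a. **Long-range couplings:** $\sigma<2$. The spins are vectors of length $s$, or spin operators with $s\in\frac12\mathbb N$.

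b. **Marginal couplings:** $\sigma=2$, the spins are vectors of length $s$, $L$ is even, and $J(z)=\kappa|z|^{-d-2}+\kappa'\mathbf 1_{|z|=1}$ with $\kappa'\ge0$.

Both assumptions are in force throughout.

**Time scale.** Let $\mathcal D=(-\Delta)^{\sigma/2}$. In case a,
$$
\mathcal Df(x)=\mathrm{p.v.}\!\int K(x-y)(f_x-f_y)\,dy,\qquad K(x)=c_{d,\sigma}\sum_{j\in\mathbb Z^d}|x+j|^{-d-\sigma},
$$
and we put $\tau=c_{d,\sigma}L^\sigma/\kappa$. In case b we put $\tau=2dL^2/(\kappa|\mathbb S^{d-1}|\log L)$. With $k_{xy}=\tau J_{xy}/N$, direct summation gives
$$
\sum_yJ_{xy}\le C,\qquad \frac\tau N\to0,\qquad \sum_{x,y:\,|x-y|\le\delta}k_{xy}|x-y|^2\le C\delta^{2-\sigma}. \tag{1.3}
$$
Moreover,
$$
\text{a: }\ \sup_{|x-y|\ge\delta}\big|N^2k_{xy}-K(x-y)\big|\to0,\qquad\quad \text{b: }\ \sum_{x,y}k_{xy}|x-y|^3\le \frac C{\log L}. \tag{1.4}
$$

**States.** A state $\rho$ is a density matrix or a probability density. For classical spins, $\operatorname{Tr}$ means integration against the uniform product probability measure. Let $Z=\operatorname{Tr}e^{-\beta H}$, $\nu=e^{-\beta H}/Z$ and
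$$
\mathcal F(\rho)=\frac\tau N\Big(\rho[H]+\frac1\beta\operatorname{Tr}\rho\log\rho+\frac1\beta\log Z\Big)\ge0. \tag{1.5}
$$
This is $\tau/(\beta N)$ times the relative entropy with respect to $\nu$, and it is conserved by (1.1). We also set
$$
\nu_h\propto\exp\Big(-\beta H+h\sum_xe\cdot S_x\Big),\qquad h=(N\tau)^{-1/2}, \tag{1.6}
$$
so that $Nh\to\infty$ and $\tau h\to0$.

**Spin field.** To each state we attach a random field $(Y_x)_{x\in\Lambda}$, with expectation $\mathbf E$. For classical spins, $Y=S$. For quantum spins, let $|\Omega\rangle$, $\Omega\in\mathbb S^2$, be the spin coherent states and $\lambda$ the uniform measure of mass $2s+1$ on $\mathbb S^2$. By [L73],
$$
\int|\Omega\rangle\langle\Omega|\,d\lambda=1,\qquad (s+1)\int\Omega\,|\Omega\rangle\langle\Omega|\,d\lambda=S.
$$
We sample $(\Omega_x)$ from the density $\langle\otimes_x\Omega_x|\rho|\otimes_x\Omega_x\rangle$ with respect to $\lambda^{\otimes\Lambda}$ and put $Y_x=(s+1)\Omega_x$.

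In both cases $|Y_x|\le s+1$, and a product of spin components at distinct sites has the same expectation for $S$ as for $Y$. Hence $u_L=N^{-1}\sum_xY_x\delta_x$ satisfies
$$
\rho[M(\varphi_1)\cdots M(\varphi_l)]=\mathbf E\prod_{i}\langle\varphi_i,u_L\rangle+O(1/N). \tag{1.7}
$$

We say that $\rho_L$ has *limit law* $\pi$ if $u_L$ converges to $\pi$ in distribution, for the weak topology on vector measures. By compactness, limit laws exist along subsequences. They are carried by functions with $|u|\le s+1$.

A *polynomial* is a linear combination of monomials $P(u)=\prod_i\langle\varphi_i,u\rangle$ with smooth $\varphi_i$. For a monomial, $\nabla P(u)=\sum_i\varphi_i\prod_{j\ne i}\langle\varphi_j,u\rangle$.

**Energy and weak formulation.** For $\xi,\xi'\in\mathbb R^3$ let $V(\xi,\xi')=|\xi||\xi'|-\xi\cdot\xi'\ge0$. We define
$$
\begin{aligned}
\text{a: }\ &\mathcal E(u)=\tfrac12\iint K(x-y)V(u_x,u_y), && B(u;\varphi)=\tfrac12\iint K(x-y)(\varphi_x-\varphi_y)\cdot(u_x\times u_y),\\
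\text{b: }\ &\mathcal E(u)=\tfrac12\|\nabla u\|^2, && B(u;\varphi)=-\textstyle\sum_j\langle\partial_j\varphi,u\times\partial_ju\rangle .
\end{aligned}\tag{1.8}
$$
For smooth $u$ we have $B(u;\varphi)=-\langle\varphi,u\times\mathcal Du\rangle$. If $|u|$ is constant, then $\mathcal E(u)=\frac12\langle u,\mathcal Du\rangle$. Since
$$
|\xi\times\xi'|^2\le2|\xi||\xi'|\,V(\xi,\xi'), \tag{1.9}
$$
for $|u|\le s+1$ we have
$$
|B(u;\varphi)|\le C\|\nabla\varphi\|_\infty\,\mathcal E(u)^{1/2}. \tag{1.10}
$$
In case a, the part of $B$ coming from $|x-y|\le\delta$ obeys (1.10) with an extra factor $\delta^{1-\sigma/2}$.

### 1.5 Structure of the proof

On the macroscopic time scale, the rate of change of $M(\varphi)$ is given by the current
$$
\mathcal J(\varphi)=\frac12\sum_{x,y}k_{xy}(\varphi_x-\varphi_y)\cdot(Y_x\times Y_y). \tag{1.11}
$$
Bonds of macroscopic length contribute a continuous function of $u_L$. The difficulty lies in the shorter bonds, whose contribution is not absolutely bounded when $\sigma\ge1$.

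Inserting rotations into the bonds of a ferromagnet cannot increase its partition function. Consequently, the energy that any state can gain from such a twist is at most its excess free energy. To first order the gain is the current, and the second-order term is controlled by (1.3). In case a this shows that short bonds carry a negligible current, at all times.

The rotations may also depend on a few sampled spins, at a cost proportional to the size of the sample. Aligning the sampled block magnetisations gives $\int\mathcal E\,d\pi\le\liminf\mathcal F$, with the sharp constant.

In case b all scales contribute equally to (1.11). Here we rotate the state about a fixed axis by the angle $tf(x)$, and compare its free energy with the energy of the rotated profile. Asymptotically both are quadratic in $t$, with the same leading coefficient, and the first dominates the second. Their linear coefficients must therefore agree, and these are the microscopic and the macroscopic current.

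Finally, we make no assumption on the set of equilibrium phases, so the modulus $|u|$ is not fixed in advance. We show that the limit equation conserves it. A weak–strong argument then concludes the proof.

### 1.6 Outline

Section 2 contains the free energy estimates. Section 3 derives the limit equation. Section 4 proves convergence to smooth solutions and Theorem 1.1. Appendix A treats long-range order.

## 2 Free energy estimates

The constants in this section do not depend on $\beta$ or on the state $\rho$.

### 2.1 Twisted partition functions

Let $0\le J'_{xy}=J'_{yx}\le J_{xy}$ and $A_{xy}=A_{yx}^{-1}\in SO(3)$, and set
$$
H^A=H-\frac12\sum_{x,y}J'_{xy}\,S_x\cdot(A_{xy}-1)S_y .
$$

**Lemma 2.1.** *For nonnegative couplings on any finite set of sites, $\operatorname{Tr}e^{-\beta H^A}\le\operatorname{Tr}e^{-\beta H}$.*

*Proof.* The exponent $-\beta H^A$ is a nonnegative combination of terms $S_x\cdot OS_y$ with $O\in SO(3)$. Replacing every $O$ by $1$ gives $-\beta H$.

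For classical spins we expand the exponential. The integral of $S^{i_1}\cdots S^{i_l}$ over the sphere is a nonnegative constant times the sum, over pairings, of products of Kronecker symbols. So $\operatorname{Tr}e^{-\beta H^A}$ is a series in products of traces of rotations, with nonnegative coefficients independent of the $O$'s. Each trace has modulus at most $3$, and equals $3$ when all $O=1$.

For quantum spins we realise spin $s$ on the symmetric subspace of $2s$ spins $\frac12$. The projection onto this subspace is an average of permutation operators. For two spins $\frac12$,
$$
S_a\cdot OS_b=\tfrac12U_bT_{ab}U_b^*-\tfrac14,
$$
where $T_{ab}$ is the transposition and $U\in SU(2)$ depends on $O$. We factor out the constants and expand the exponential. The trace of a product of permutations and one-site unitaries is a product, over the cycles of the total permutation, of traces of $2\times2$ unitaries. Each has modulus at most $2$, and equals $2$ when all $U=1$. ∎

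The next lemma allows the twist to depend on part of the spin field.

**Lemma 2.2.** *Let $W\subset\Lambda$ and let the $A_{xy}$ be measurable functions of $(Y_z)_{z\in W}$. Then*
$$
\frac12\sum_{x,y}J'_{xy}\,\mathbf E\big[Y_x\cdot(A_{xy}-1)Y_y\big]\le\frac N\tau\mathcal F(\rho)+C|W|.
$$

*Proof.* By (1.3), the terms with $x\in W$ or $y\in W$ contribute at most $C|W|$. Let $\hat H$ be $H$ with the bonds meeting $W$ deleted, so that $\|H-\hat H\|\le C|W|$. For $\Omega=(\Omega_z)_{z\in W}$, let $\hat H(\Omega)$ be $\hat H$ twisted by $A(\Omega)$. It acts on the spins outside $W$, whose trace we denote by $\operatorname{Tr}'$.

In the quantum case, put $G=\int|\Omega\rangle\langle\Omega|\otimes\hat H(\Omega)\,d\lambda^{\otimes W}$. For a unit vector $\psi$, the partial inner products $\psi_\Omega=\langle\Omega|\psi\rangle$ satisfy $\int\|\psi_\Omega\|^2d\lambda^{\otimes W}=1$. Jensen's inequality gives
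$$
e^{-\beta\langle\psi|G|\psi\rangle}\le\int\langle\psi_\Omega|e^{-\beta\hat H(\Omega)}|\psi_\Omega\rangle\,d\lambda^{\otimes W}.
$$
We sum over an eigenbasis of $G$ and apply Lemma 2.1:
$$
\operatorname{Tr}e^{-\beta G}\le\int\operatorname{Tr}'e^{-\beta\hat H(\Omega)}d\lambda^{\otimes W}\le\operatorname{Tr}e^{-\beta\hat H}\le Ze^{C\beta|W|}.
$$
In the classical case, $G$ is $\hat H$ twisted by $A((S_z)_{z\in W})$, and the same bound follows from Fubini's theorem.

By the Gibbs variational principle,
$$
\rho[G]+\beta^{-1}\operatorname{Tr}\rho\log\rho\ge-\beta^{-1}\log Z-C|W|.
$$
Hence $\rho[\hat H-G]\le\frac N\tau\mathcal F(\rho)+C|W|$. The left side is the sum in the statement restricted to $x,y\notin W$. ∎

### 2.2 Currents and block spins

**Lemma 2.3.** *Let $b_{xy}=-b_{yx}\in\mathbb R^3$ and let $P$ be a polynomial. Then*
$$
\Big|\mathbf E\Big[P(u_L)\sum_{x,y}k_{xy}\,b_{xy}\cdot(Y_x\times Y_y)\Big]\Big|\le C_P\Big(\mathcal F(\rho)+\frac\tau N\Big)^{1/2}\Big(\sum_{x,y}k_{xy}|b_{xy}|^2\Big)^{1/2}.
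$$

*Proof.* It suffices to take $P=\prod_{i\le l}\langle\varphi_i,\cdot\rangle$. Fix $z_1,\dots,z_l\in\Lambda$ and $t\in\mathbb R$. Put $\xi=\prod_i\varphi_i(z_i)\cdot Y_{z_i}$, which is bounded, and $A_{xy}=\exp(-t\xi[b_{xy}])$. Since $|e^{[b]}-1-[b]|\le|b|^2/2$ for every $b$,
$$
Y_x\cdot(A_{xy}-1)Y_y\ge t\xi\,b_{xy}\cdot(Y_x\times Y_y)-C_Pt^2|b_{xy}|^2 .
$$
Apply Lemma 2.2 with $J'=J$ and $W=\{z_1,\dots,z_l\}$, and average over the $z_i$. This turns $\xi$ into $P(u_L)$. The expectation $X$ in the statement therefore satisfies
$$
\tfrac t2X\le\mathcal F(\rho)+Cl\frac\tau N+C_Pt^2\sum_{x,y} k_{xy}|b_{xy}|^2\qquad\text{for all }t.
$$
Optimising in $t$ gives the claim. ∎

For $Q\subset\Lambda$ we write $Y_Q=|Q|^{-1}\sum_{x\in Q}Y_x$.

**Lemma 2.4.** *Let $Q_1,\dots,Q_r\subset\Lambda$ be disjoint and nonempty, and let $0\le\gamma_{ij}=\gamma_{ji}\le|Q_i||Q_j|\min_{Q_i\times Q_j}J_{xy}$. For every integer $q\ge1$,*
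$$
\frac12\sum_{i\ne j}\gamma_{ij}\Big(\mathbf E\,V(Y_{Q_i},Y_{Q_j})-Cq^{-1/2}\Big)\le\frac N\tau\mathcal F(\rho)+Crq .
$$

*Proof.* Draw $q$ independent uniform sites from each $Q_i$. Let $W$ be the set of all drawn sites and $\xi_i$ the sample mean of $Y$ in $Q_i$. On average over the draws, $|\xi_i-Y_{Q_i}|\le Cq^{-1/2}$.

Choose $A_{ij}=A_{ji}^{-1}$ measurably with $\xi_i\cdot A_{ij}\xi_j=|\xi_i||\xi_j|$. Then
$$
Y_{Q_i}\cdot(A_{ij}-1)Y_{Q_j}\ge V(Y_{Q_i},Y_{Q_j})-C|\xi_i-Y_{Q_i}|-C|\xi_j-Y_{Q_j}| .
$$
Use Lemma 2.2 with $J'_{xy}=\gamma_{ij}/(|Q_i||Q_j|)$ and $A_{xy}=A_{ij}$ on $Q_i\times Q_j$, and average over the draws. ∎

We close this section with an identity. For smooth $R:\mathbb T^d\to SO(3)$, let $\rho^R$ be $\rho$ with each $S_x$ rotated by $R_x$. It has the same entropy as $\rho$, and its spin field is $(R_xY_x)$. Let $[b_{xy}]$ be the antisymmetric part of $R_x^{\mathsf T}R_y$. The symmetric part is $1-\frac12(R_x-R_y)^{\mathsf T}(R_x-R_y)$. Hence
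$$
\mathcal F(\rho^R)=\mathcal F(\rho)+\frac12\sum_{x,y}k_{xy}\,\mathbf E\big[b_{xy}\cdot(Y_x\times Y_y)\big]+\mathbf E\,\mathcal Q_R, \tag{2.1}
$$
where $\mathbf E$ refers to $\rho$ and
$$
\mathcal Q_R=\frac14\sum_{x,y}k_{xy}\,(R_x-R_y)Y_x\cdot(R_x-R_y)Y_y .
$$

## 3 Identification of the limit points

### 3.1 Compactness

We write $\mathbf E_t$ for the expectation attached to $\rho_L(t)$.

**Proposition 3.1.** *Let $\sup_L\mathcal F(\rho_L)<\infty$. Let $P=\prod_{i\le l}\langle\varphi_i,\cdot\rangle$ and $G_L(t)=\rho_L(t)[M(\varphi_1)\cdots M(\varphi_l)]$. Then, uniformly in $t$,*
$$
G_L'(t)=\mathbf E_t\,\mathcal J(\nabla P(u_L))+O(\tau/N),\qquad|G_L'(t)|\le C_P. \tag{3.1}
$$
*Moreover, along a subsequence $\rho_L(t)$ has a limit law $\pi_t$ for every $t\in\mathbb R$, and $t\mapsto\pi_t$ is weakly continuous.*

*Proof.* By (1.1), the derivative of $M(\varphi)$ is (1.11) with $S$ in place of $Y$. Apply the Leibniz rule and expand into sums over sites. Terms with distinct sites have the same expectation for $S$ and $Y$. The other terms have total size at most $CN^{-1}\sum k_{xy}\le C\tau/N$. This proves the identity. The bound follows from Lemma 2.3, (1.3) and the conservation of $\mathcal F$.

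By the Arzelà–Ascoli theorem, along a subsequence $G_L$ converges locally uniformly for all monomials built from a countable dense set of test functions. By (1.7), all limit laws of $\rho_L(t)$ along this subsequence have the same moments, and these moments are continuous in $t$. They determine the law by the Stone–Weierstrass theorem. ∎

It remains to prove two static facts. If $\sup_L\mathcal F(\rho_L)<\infty$ and $\rho_L$ has limit law $\pi$, we claim that
$$
\int\mathcal E\,d\pi\le\liminf_{L}\mathcal F(\rho_L), \tag{3.2}
$$
and that, for all polynomials $P$ and smooth $\varphi$,
$$
\lim_L\mathbf E\big[P(u_L)\mathcal J(\varphi)\big]=\int P(u)B(u;\varphi)\,d\pi . \tag{3.3}
$$

### 3.2 Long-range couplings

**Proposition 3.2.** *In case a, (3.2) and (3.3) hold.*

*Proof.* Partition $\mathbb T^d$ into dyadic cubes of side $\eta$. Let $u^\eta$ be the function equal on each cube to the average of $u$ there. On a product of two cubes with disjoint closures, let $K^\eta(x,y)$ be the infimum of $K(x-y)$ over that product. Let $K^\eta=0$ elsewhere.

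Apply Lemma 2.4 to the cubes, with $\gamma_{ij}$ maximal for pairs with disjoint closures and zero otherwise. Multiply by $\tau/N$, let $L\to\infty$ using (1.4), and then let $q\to\infty$. This gives
$$
\frac12\int\!\!\iint K^\eta(x,y)\,V(u^\eta_x,u^\eta_y)\,dx\,dy\,d\pi\le\liminf_L\mathcal F(\rho_L).
$$
As $\eta\to0$ we have $u^\eta\to u$ and $K^\eta(x,y)\to K(x-y)$ almost everywhere. Fatou's lemma yields (3.2).

For (3.3), take a continuous cutoff $0\le\chi(|x-y|)\le1$, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. Split both $\mathcal J$ and $B$ accordingly. By (1.4), the part of $\mathcal J$ with the factor $1-\chi$ differs by $o(1)$ from the corresponding part of $B(u_L;\varphi)$, which is a continuous function of $u_L$. So these parts converge.

The parts with the factor $\chi$ contribute $O(\delta^{1-\sigma/2})$, uniformly in $L$. For $\mathcal J$ this follows from Lemma 2.3 and (1.3). For $B$ it follows from (3.2) and the remark after (1.10). Let $\delta\to0$. ∎

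### 3.3 Marginal couplings

In this subsection, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ applied to functions on $\Lambda$ refer to the normalised counting measure. Let $\mathcal D_Lg(x)=\tau\sum_yJ_{xy}(g_x-g_y)$ and $a=\beta N/\tau$.

The couplings of case b are reflection positive. Therefore Gaussian domination holds [FILS78]: for every $g:\Lambda\to\mathbb R^3$,
$$
\nu\big[\exp\big(a\langle\mathcal D_Lg,Y\rangle\big)\big]\le\exp\big(\tfrac a2\langle g,\mathcal D_Lg\rangle\big). \tag{3.4}
$$
We combine this with the entropy inequality
$$
\mathbf E\,\Phi\le\mathcal F(\rho)+a^{-1}\log\nu[e^{a\Phi}]. \tag{3.5}
$$
The symbol of $\mathcal D_L$ at $p\in\mathbb Z^d\cap(-\frac L2,\frac L2]^d$ is $\varepsilon_L(p)=\tau\sum_zJ(z)(1-\cos(2\pi p\cdot z/L))$. By the choice of $\tau$, $\varepsilon_L(p)\to|2\pi p|^2$ for fixed $p$. Keeping only the terms $|z|\le\max(1,L/(2|p|))$ gives, for $p\neq0$,
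$$
\varepsilon_L(p)\ge c\,\tau L^{-2}|p|^2\log(2+L/|p|). \tag{3.6}
$$

**Lemma 3.3.** *In case b, let $\sup_L\mathcal F(\rho_L)<\infty$ and let $\rho_L$ have limit law $\pi$. For smooth $R$,*
$$
\lim_L\mathbf E\,\mathcal Q_R=\frac12\sum_j\int\|(\partial_jR)u\|^2\,d\pi .
$$

*Proof.* We first show that intermediate frequencies carry little mass. Fix $p_0\ge1$ and $\eta<\frac12$. Let $\Pi$ be the Fourier projection onto $I=\{p_0\le|p|\le\eta L\}$ and let $\mu=\min_I\varepsilon_L$. By (3.6), $\mu\ge cp_0^2$ for large $L$.

Take $g=\mathcal D_L^{-1}f$ in (3.4) and integrate over a centred Gaussian field $f$ with covariance $\frac\mu{2a}\Pi$. We obtain
$$
\nu\big[e^{a\mu\|\Pi Y\|^2/4}\big]\le\prod_{p\in I}\Big(1-\frac\mu{2\varepsilon_L(p)}\Big)^{-3/2}\le\exp\sum_{p\in I}\frac{3\mu}{2\varepsilon_L(p)} .
$$
By (3.5), (3.6) and $d\ge3$,
$$
\mathbf E\|\Pi Y\|^2\le\frac{4\mathcal F(\rho_L)}\mu+\frac6a\sum_{p\in I}\frac1{\varepsilon_L(p)}\le C\big(p_0^{-2}+\eta^{d-2}\big). \tag{3.7}
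$$

Next, let $\Gamma^{ij}(x)=\frac12\tau J_{x0}\,x_ix_j$ and $(\Gamma^{ij}*Y)_x=\sum_y\Gamma^{ij}(x-y)Y_y$. A Taylor expansion of $R$ and (1.4) give
$$
\mathcal Q_R=\frac12\sum_{i,j}\big\langle(\partial_iR)Y,(\partial_jR)(\Gamma^{ij}*Y)\big\rangle+O(1/\log L).
$$
Up to an error of $\ell^1$ norm $O(1/\log L)$, we have $\Gamma^{ij}(z/L)=d\,z_iz_j|z|^{-d-2}/(|\mathbb S^{d-1}|\log L)$. Hence the symbol of $\Gamma^{ij}$ is uniformly bounded and tends to $\delta_{ij}$ at each fixed $p$. By summation by parts, it is $O(1/(\eta\log L))$ for $|p|>\eta L$.

Let $\Pi_0$ be the projection onto $|p|<p_0$. With (3.7) we conclude that
$$
\limsup_L\mathbf E\|\Gamma^{ij}*Y-\delta_{ij}\Pi_0Y\|^2\le C\big(p_0^{-2}+\eta^{d-2}\big).
$$
Finally, $\langle(\partial_jR)Y,(\partial_jR)\Pi_0Y\rangle$ is a polynomial in $u_L$. Let $L\to\infty$, then $\eta\to0$ and $p_0\to\infty$. ∎

**Proposition 3.4.** *In case b, (3.2) and (3.3) hold.*

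*Proof.* For trigonometric polynomials $g_1,\dots,g_l$ put
$$
\Phi=\max_i\big(\langle\mathcal D_Lg_i,Y\rangle-\tfrac12\langle g_i,\mathcal D_Lg_i\rangle\big).
$$
By (3.4), $\nu[e^{a\Phi}]\le l$. Since $a\to\infty$, (3.5) gives
$$
\int\max_i\big(\langle-\Delta g_i,u\rangle-\tfrac12\|\nabla g_i\|^2\big)\,d\pi\le\liminf_L\mathcal F(\rho_L).
$$
Letting the $g_i$ exhaust a countable dense set proves (3.2).

For (3.3), we first take $P=1$. By linearity we may assume that $\varphi=f\omega$, with $f$ scalar and $\omega$ a fixed unit vector. Let $t\in\mathbb R$ and $R=\exp(tf[\omega])$. In (2.1) we then have $b_{xy}=-\sin(t(f_x-f_y))\,\omega$. By (1.4) and Lemma 3.3,
$$
\mathcal F(\rho_L^R)=\mathcal F(\rho_L)-t\,\mathbf E\mathcal J(\varphi)+\frac{t^2}2\iint|\nabla f|^2|\omega\times u|^2dx\,d\pi+o(1).
$$
On the other hand, for $u\in H^1$,
$$
\mathcal E(Ru)=\mathcal E(u)-t\,B(u;\varphi)+\frac{t^2}2\int|\nabla f|^2|\omega\times u|^2dx .
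$$
Apply (3.2) to $\rho_L^R$, whose limit law is that of $Ru$. The quadratic terms cancel, leaving
$$
\limsup_L\ t\Big(\mathbf E\mathcal J(\varphi)-\int B(u;\varphi)\,d\pi\Big)\le\sup_L\mathcal F(\rho_L).
$$
Since $t\in\mathbb R$ is arbitrary, the bracket tends to zero.

For general $P$, after an affine change we may assume that $1\le P(u_L)\le2$. Then $\rho_L'=P(u_L)\rho_L/\mathbf EP(u_L)$ is a state, and $\rho_L=\frac12(\rho'_L+\rho''_L)$ for another state $\rho_L''$. The entropy of mixing is at most $\log2$, so $\mathcal F(\rho_L')\le2\mathcal F(\rho_L)+2a^{-1}\log2$. The limit law of $\rho_L'$ is $P\pi/\int P\,d\pi$. Apply the case $P=1$ to $\rho'_L$. ∎

We can now state the limit equation in both cases.

**Theorem 3.5.** *Let $\sup_L\mathcal F(\rho_L)<\infty$ and let $(\pi_t)$ be as in Proposition 3.1. For all $t\in\mathbb R$ we have $\int\mathcal E\,d\pi_t\le\limsup_L\mathcal F(\rho_L)$. For all polynomials $P$,*
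$$
\int P\,d\pi_t=\int P\,d\pi_0+\int_0^t\!\!\int B(u;\nabla P(u))\,d\pi_r\,dr . \tag{3.8}
$$

*Proof.* Since $\mathcal F$ is conserved, (3.2) and (3.3) apply at each time. Integrate (3.1) and use dominated convergence. ∎

## 4 Hydrodynamic limit

In this section $(\pi_t)$ is a family as in Theorem 3.5.

**Conservation of the modulus.** In case a, the energy $\mathcal E$ controls the direction of $u$ but not its modulus. This suffices, because the flux of $|u|^2$ is a determinant, which is of second order in differences of directions.

**Proposition 4.1.** *If $\pi_0=\delta_{u_0}$, then for every $t$ we have $|u|=|u_0|$ almost everywhere, for $\pi_t$-almost every $u$.*

*Proof.* Let $\zeta$ be a smooth scalar function and $\vartheta_\epsilon$ an even standard mollifier supported in $|x|\le\epsilon$. Let $\Theta_\epsilon$ be the symmetric operator with kernel $\frac12(\zeta_x+\zeta_z)\vartheta_\epsilon(x-z)$. The kernel is smooth. Truncating its Fourier series and using (1.10), we see that (3.8) holds for $P(u)=\langle u,\Theta_\epsilon u\rangle^l$, $l=1,2$.

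We claim that, for $|u|\le s+1$ with $\mathcal E(u)<\infty$,
$$
|B(u;\Theta_\epsilon u)|\le C(1+\mathcal E(u)),\qquad\lim_{\epsilon\to0}B(u;\Theta_\epsilon u)=0. \tag{4.1}
$$
Given this, dominated convergence shows that the first two moments of $\int\zeta|u|^2$ under $\pi_t$ do not depend on $t$. Hence $\int\zeta|u|^2=\int\zeta|u_0|^2$ almost surely. A countable dense set of $\zeta$ gives the result.

In case b, the operators $\Theta_\epsilon$ are uniformly bounded on $H^1$, $\Theta_\epsilon u\to\zeta u$ in $H^1$, and $B(u;\zeta u)=0$. This proves (4.1).

In case a,
$$
B(u;\Theta_\epsilon u)=\frac12\iiint K(x-y)\big(\Theta_\epsilon(x,z)-\Theta_\epsilon(y,z)\big)\det(u_x,u_y,u_z).
$$
The difference of kernels is bounded by
$$
C\epsilon^{-d}\min(1,|x-y|/\epsilon)\big(\mathbf 1_{|x-z|\le\epsilon}+\mathbf 1_{|y-z|\le\epsilon}\big).
$$
By symmetry it is enough to treat the first indicator. Write $V_{xy}=V(u_x,u_y)$. From
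$$
|u_x|\,|\det(u_x,u_y,u_z)|\le|u_x\times u_y|\,|u_x\times u_z|
$$
and (1.9), we get $|\det(u_x,u_y,u_z)|\le C(V_{xy}V_{xz})^{1/2}$.

Moreover, $\int K(x)\min(1,|x|/\epsilon)^2dx\le C\epsilon^{-\sigma}$, and $K(x)\ge c\epsilon^{-d-\sigma}$ for $|x|\le\epsilon$. The Cauchy–Schwarz inequality therefore gives
$$
|B(u;\Theta_\epsilon u)|\le C\,\mathcal E(u)^{1/2}\Big(\iint_{|x-z|\le\epsilon}K(x-z)V_{xz}\Big)^{1/2},
$$
which implies (4.1). ∎

**Weak–strong uniqueness.**

**Theorem 4.2.** *Let $w$ be a smooth solution of (1.2) on $[0,T]$. Let $\sup_L\mathcal F(\rho_L)<\infty$ and let $\rho_L$ have limit law $\delta_{w(0)}$. If $\sigma>1$, assume that $\limsup_L\mathcal F(\rho_L)\le\mathcal E(w(0))$. Then for every smooth $\varphi$,*
$$
\lim_L\ \sup_{0\le t\le T}\ \rho_L(t)\big[(M(\varphi)-\langle\varphi,w(t)\rangle)^2\big]=0 .
$$

*Proof.* By (1.7) and the Lipschitz bound in (3.1), it suffices to show that $\pi_t=\delta_{w(t)}$ along every subsequence as in Proposition 3.1.

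A smooth solution conserves $|w|$ pointwise, and it conserves $\langle w,\mathcal Dw\rangle$. By Proposition 4.1, $|u|=|w(0)|$ almost surely under $\pi_t$, and this function is Lipschitz. In case a we have
$$
|u_x-u_y|^2=2V(u_x,u_y)+(|u_x|-|u_y|)^2 .
$$
So in both cases $u\in H^{\sigma/2}$, and $\frac12\langle u,\mathcal Du\rangle-\mathcal E(u)$ takes the same value for $u$ as for $w(0)$.

Put $v=u-w(t)$ and let $\phi$ be smooth. The Cauchy–Schwarz inequality, together with $v_x\times v_y=v_x\times(v_y-v_x)$ in case a, gives
$$
|B(v;\phi)|\le C_\phi\|v\|\,\langle v,\mathcal Dv\rangle^{1/2}. \tag{4.2}
$$
Thus $B(\cdot\,;\phi)$ is a continuous quadratic form on $H^{\sigma/2}$. By density of smooth functions,
$$
B(u;\phi)=-\langle\phi,u\times\mathcal Dw\rangle-\langle v,\mathcal D(\phi\times w)\rangle+B(v;\phi).
$$
By (1.10), equation (3.8) for linear $P$ extends to smooth time-dependent test functions. We take $\phi=w$ and $\phi=\mathcal Dw$. Since $\partial_tw=\mathcal Dw\times w$, the terms of order zero and one in $v$ cancel. For almost every $t$,
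$$
\frac d{dt}\int\langle w,u\rangle\,d\pi_t=\int B(v;w)\,d\pi_t,\qquad\frac d{dt}\int\langle\mathcal Dw,u\rangle\,d\pi_t=\int B(v;\mathcal Dw)\,d\pi_t. \tag{4.3}
$$
As $\|u\|=\|w(t)\|=\|w(0)\|$, the first identity reads
$$
\frac12\int\|v\|^2d\pi_t=-\int_0^t\!\!\int B(v;w)\,d\pi_r\,dr. \tag{4.4}
$$

Let $\sigma\le1$. By antisymmetry of the cross product,
$$
B(v;w)=\frac{(2\pi)^\sigma}2\sum_{p,p'}\big(|p|^\sigma-|p'|^\sigma\big)\,\hat w(-p-p')\cdot\big(\hat v(p)\times\hat v(p')\big).
$$
Since $\big||p|^\sigma-|p'|^\sigma\big|\le|p+p'|^\sigma$, Young's inequality gives $|B(v;w)|\le C\|v\|^2$. Gronwall's lemma applied to (4.4) shows that $v=0$ almost surely.

Let $\sigma>1$. The energy hypothesis and Theorem 3.5 give $\int\langle u,\mathcal Du\rangle\,d\pi_t\le\langle w(0),\mathcal Dw(0)\rangle$. With the second identity in (4.3),
$$
\frac12\int\langle v,\mathcal Dv\rangle\,d\pi_t\le-\int_0^t\!\!\int B(v;\mathcal Dw)\,d\pi_r\,dr .
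$$
Add (4.4) and use (4.2). Gronwall's lemma again gives $v=0$. ∎

**Twisted Gibbs states.** We use the Lee–Yang theorem for the Heisenberg ferromagnet. It states that
$$
\mathcal Z(\mathbf z)=\operatorname{Tr}\exp\Big(-\beta H+\sum_xz_x\,e\cdot S_x\Big)\ne0\qquad\text{if }\operatorname{Re}z_x>0\text{ for all }x.
$$
See [A70, SF71] for quantum spins and [DN75] for classical spins.

**Proposition 4.3.** *Suppose that $m_L\to m$ along a subsequence, and let $R$ be smooth. Along this subsequence, $\nu_h^R$ has limit law $\delta_{mRe}$ and $\mathcal F(\nu_h^R)\to\mathcal E(mRe)$.*

*Proof.* The field does not decrease the partition function, by Jensen's inequality. Hence $\mathcal F(\nu_h)\le s\tau h/\beta\to0$. Let $\pi$ be a limit law of $\nu_h$. We show that $\pi=\delta_{me}$.

Let $f$ be smooth and real with $|f|\le1$. By the Lee–Yang theorem,
$$
g(z)=\log\frac{\mathcal Z(h(1+zf))}{\mathcal Z(h)}
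$$
is holomorphic for $|z|<1$, with $g(0)=0$. For self-adjoint $X_1,X_2$ we have $|\operatorname{Tr}e^{X_1+iX_2}|\le\operatorname{Tr}e^{X_1}$, by the Trotter formula and Hölder's inequality. Thus $\operatorname{Re}g\le sNh$, and Carathéodory's inequality gives $|g''(0)|\le4sNh$.

Let $X=M(fe)-\nu_h[M(fe)]$. For classical spins, $\nu_h[X^2]=(Nh)^{-2}g''(0)$. For quantum spins, $(Nh)^{-2}g''(0)$ is the Duhamel product of $X$ with itself. Expanding in an eigenbasis and using $y\coth y\le1+y^2/3$, as in [DLS78], we get
$$
\nu_h[X^2]\le\frac{g''(0)}{(Nh)^2}+\frac\beta{12}\big\|[X,[H,X]]\big\|\le\frac{4s}{Nh}+\frac CN\to0 .
$$
By translation invariance, $\nu_h[M(fe)]\to m\int f$. Hence $e\cdot u\equiv m$ almost surely.

Next, let $M^j=N^{-1}\sum_xS^j_x$. Since $H$ is rotation invariant,
$$
\nu_h\big[(M^1)^2+(M^2)^2\big]=\frac{m_L}N\cdot\begin{cases}2/h&\text{for classical spins},\\ \coth(h/2)&\text{for quantum spins}.\end{cases}
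$$
The first formula is an integration by parts along global rotations. The second follows from $\nu_h[S^+S^-]=e^h\nu_h[S^-S^+]$ and $[S^+,S^-]=2S^3$ for the total spin. Both right sides tend to zero, so $\int u=me$ almost surely.

By (3.2), $\mathcal E(u)=0$ almost surely. Thus $u(x)=|u(x)|\,\omega$ for a constant unit vector $\omega$. Together with the two preceding facts, this forces $u\equiv me$. It follows that $\nu_h^R$ has limit law $\delta_{mRe}$.

Finally, we use (2.1) with $\rho=\nu_h$. The first term tends to zero. So does the second, by Lemma 2.3, because $|b_{xy}|\le C|x-y|$. In case a, (1.3) and (1.4) give
$$
\mathbf E\mathcal Q_R\to\frac{m^2}4\iint K(x-y)|R_xe-R_ye|^2=\mathcal E(mRe).
$$
In case b, $\mathbf E\mathcal Q_R\to\mathcal E(mRe)$ by Lemma 3.3. ∎

**Proof of Theorem 1.1.** Every subsequence has a further subsequence along which $m_L\to m\in[0,s]$. The function $w(t)=m\,n(mt)$ solves (1.2) on $[0,T/s]$. By Proposition 4.3, Theorem 4.2 applies to $\rho_L=\nu_h^R$. Since $m_Ln(m_Lt)\to w(t)$ uniformly, part i follows.

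For part ii, let $|M|^2=\sum_j(M^j)^2$. Passing from $\nu$ to $\nu_h$ reweights the law of the length $\ell$ of the total spin. The weight is $\sinh(h\ell)/(h\ell)$ for classical spins, and $\sinh(h(\ell+\frac12))/((2\ell+1)\sinh(h/2))$ for quantum spins. Both are increasing in $\ell$, so $\nu_h[|M|^2]\ge\nu[|M|^2]$. By Proposition 4.3 and (1.7), $\nu_h[|M|^2]\to m^2$. Proposition A.1 then bounds every limit point $m$ away from zero for $\beta\ge\beta_0$. ∎

## A Long-range order

**Proposition A.1.** *There is $\beta_0<\infty$ such that $\liminf_L\nu[|M|^2]\ge s^4/(4(s+1)^2)$ for all $\beta\ge\beta_0$.*

*Proof.* We work in the state $\nu$, for which $\mathcal F=0$. Fix an integer $\ell_0$. Bisect every side of $\Lambda$ as evenly as possible, and iterate until the side lengths lie between $\ell_0$ and $2\ell_0+1$ lattice sites. The boxes of generation $j\le j_0$ have sides comparable to $\ell_j=2^{-j}L$. Put
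$$
a_j=\sum_{Q\text{ of generation }j}\frac{|Q|}N\,\mathbf E|Y_Q| .
$$

Let $Q,Q'$ be distinct boxes of generation $j$ with the same parent. By Assumption 1.2, Lemma 2.4 applies with $r=2$ and $\gamma_{12}=c\ell_j^{d-\sigma}$. Choosing $q=\lceil\ell_j^{2(d-\sigma)/3}\rceil$ gives, uniformly in $\beta$,
$$
\mathbf E\,V(Y_Q,Y_{Q'})\le C\ell_j^{-(d-\sigma)/3}.
$$
If a box $\bar Q$ has children $Q_i$ with volume fractions $\alpha_i$, then
$$
\Big(\sum_i\alpha_i|Y_{Q_i}|\Big)^2-|Y_{\bar Q}|^2=\sum_{i,i'}\alpha_i\alpha_{i'}V(Y_{Q_i},Y_{Q_{i'}}).
$$
Hence $a_{j-1}\ge a_j-C\ell_j^{-(d-\sigma)/6}$. Summing over $j$,
$$
\mathbf E|Y_\Lambda|=a_0\ge a_{j_0}-C\ell_0^{-(d-\sigma)/6}. \tag{A.1}
$$

It remains to bound $a_{j_0}$. In the variational principle, use as trial state the fully polarised state for quantum spins. For classical spins, use independent spins, uniform in a cap of radius $\beta^{-1/2}$. For $\beta\ge2$ this gives
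$$
\sum_{x,y}J_{xy}\,\nu[s^2-S_x\cdot S_y]\le CN\beta^{-1}\log\beta .
$$
Each term is nonnegative and $\nu$ is translation invariant. So the boxes of generation $j_0$ satisfy $\mathbf E|Y_Q|^2\ge s^2-C(\ell_0)\beta^{-1}\log\beta$. Since $|Y_Q|\le s+1$,
$$
a_{j_0}\ge\frac{s^2-C(\ell_0)\beta^{-1}\log\beta}{s+1}.
$$
Choose first $\ell_0$ and then $\beta_0$ large. By (A.1), $\mathbf E|Y_\Lambda|\ge s^2/(2(s+1))$ for large $L$, and (1.7) concludes the proof. ∎
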